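\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Commuting ordinary differential operators with periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every irreducible projective curve with a marked smooth point is the spectral curve of a commutative ring of ordinary differential operators with smooth periodic complex coefficients, of any prescribed rank $r\ge 2$. We also prove that every commutative ring of periodic operators containing a normalized operator is a limit of isomorphic rings, with the same period, which lie in rings of rank one. In particular, finite-gap operators are dense among normalized periodic operators of any order, and every curve is covered by the spectral curve of a periodic finite-gap operator.

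The proofs use the presentation of the centraliser of a periodic operator as the algebra of polynomial matrices commuting with its monodromy.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study commutative subrings of $\cD=C^\infty(\R/2\pi\Z,\C)[\partial]$, the ring of ordinary differential operators with smooth periodic coefficients.

Locally in $x$, commutative rings of ordinary differential operators were classified by Burchnall and Chaundy \cite{BC} and by Krichever \cite{Kr1}, \cite{Kr2}. Such a ring is isomorphic to $\mathcal O(C\setminus p)$, where $C$ is a projective curve (the spectral curve) and $p$ is a smooth point. Its rank is the greatest common divisor of the orders of its elements. Every pair $(C,p)$ occurs in every rank. Periodicity is a global condition, and in rank one it restricts the curve: the Floquet multiplier gives a differential with a double pole at $p$ and periods in $2\pi i\Z$, which a very general curve of genus $g\ge2$ does not have.

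The study of periodic commuting operators of rank $r\ge 2$ was started by Novikov \cite{N} and by Grinevich and Novikov \cite{GN}. In this case the Bloch function lives on an $r$-sheeted cover of $C\setminus p$, in general of infinite genus. Examples come from the explicit formulae of Krichever and Novikov in genus one \cite{KN}, and from the work of Mironov \cite{M1}, \cite{M2}, who found operators of rank two for special hyperelliptic curves of each genus. Two basic questions have, as far as we know, remained open. Which curves are spectral curves of periodic rings of rank $r$? Are the rings with a cover of finite genus dense, when both the curve $C$ and the period are fixed? We answer both.

Put $D=-i\partial$. An operator $L=D^n+\sum_{j=2}^n u_jD^{n-j}$ with $n\ge 2$ is called {\it normalized}. A normalized $L\in\cD$ is called {\it finite-gap} if its centraliser in $\cD$ has rank one.

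\begin{theorem}\label{T:exist}
Let $C$ be an integral projective curve over $\C$, let $p\in C$ be a smooth point, and let $r\ge2$. There is an embedding $f\mapsto L_f$ of $\mathcal O(C\setminus p)$ into $\cD$ such that $L_f$ has constant highest coefficient and $\ord L_f$ is $r$ times the order of the pole of $f$. The image can be chosen inside a commutative subring of $\cD$ of rank one.
\end{theorem}

Thus $C$ has a cover of degree $r$, totally ramified over $p$, which is the spectral curve of a periodic finite-gap operator.

\begin{theorem}\label{T:ring}
Let $B\subset\cD$ be a commutative $\C$-algebra containing a normalized operator $L$. There are order preserving embeddings $\iota_k:B\to\cD$ such that $\iota_k(L)$ is finite-gap and, for every $Q\in B$, the coefficients of $\iota_k(Q)$ converge in $C^\infty$ to those of $Q$.
\end{theorem}

For a single operator we have a more precise statement.

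\begin{theorem}\label{T:one}
Let $L\in\cD$ be normalized of order $n$. For all large $N$ there is a finite-gap operator $L_N\in\cD$ of order $n$ with the following properties.
\begin{enumerate}
\item The coefficients of $L_N$ and $L$ have the same Fourier modes $m$ with $|m|\le N$, and $L_N-L=O(N^{-k})$ in $C^s$ for all $k,s$.
\item The spectral curve of the centraliser of $L_N$ has arithmetic genus at most $(n-1)N$.
\item Each of the identities $\bar L=(-1)^nL$, $L^t=(-1)^nL$, $L^*=L$ which holds for $L$ holds for $L_N$.
\end{enumerate}
\end{theorem}

For $n=2$ the density of finite-gap operators is due to Marchenko and Ostrovskii \cite{MO} for real potentials and to Sansuc and Tkachenko \cite{ST} for complex ones. Inverse problems for third order operators with small coefficients were studied by McKean \cite{McK}, and a density theorem for two-dimensional operators was proved by Krichever \cite{Kr3}. Our proof of theorem \ref{T:one} extends to order $n$ the Lyapunov--Schmidt reduction of Kappeler and Mityagin \cite{KM} and the adapted Fourier coefficients of P\"oschel \cite{P}, cf.\ also \cite{DM}.

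Closing the gaps of $L$ need not preserve the operators commuting with $L$, so theorem \ref{T:ring} requires a further argument. We replace these operators by polynomial matrices acting on the solutions of $Ly=\lambda y$, a device going back to \cite{BC} (cf.\ the matrix form of the centraliser of $\partial^k$ in \cite[Sec. 3]{GZ}). These matrices force some of the gaps to be closed. We show that they survive a small finite-gap perturbation, provided it keeps these gaps closed and keeps finitely many jets of the monodromy. For theorem \ref{T:exist} we regard the functional parameters of \cite{KN} as controls. We choose them so that the coefficients close up to a high finite order, and then use the same perturbation result to make the coefficients smooth.

The rings in theorems \ref{T:exist} and \ref{T:ring} have complex coefficients. We do not claim real or self-adjoint versions of these two theorems.

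The paper is organised as follows. In section \ref{S:Floquet} we describe the Bloch solutions at high energies, construct coordinates in which the gaps are linear functions, and describe the centraliser in matrix form. In section \ref{S:approx} we prove theorems \ref{T:one} and \ref{T:ring}. In section \ref{S:exist} we prove theorem \ref{T:exist}.

\subsection{List of notations}

1. A normalized operator is identified with $u=(u_2,\ldots,u_n)$, where $u_j=\sum_k\hat u_j(k)e^{ikx}$. For an integer $s\ge0$ put
$$
a(k)=\sum_j(1+|k|)^{n-j}|\hat u_j(k)|,\qquad \|u\|_s=\sum_k(1+|k|)^sa(k).
$$
$\cU_s$ is the complex Banach space with this norm. Its elements are of class $C^s$.

2. $\Phi(x,\lambda)$ is the fundamental matrix of $Ly=\lambda y$, with columns of the form $(y,Dy,\ldots,D^{n-1}y)^t$ and $\Phi(0,\lambda)=1$. Solutions are identified with their initial data. $M(\lambda)=\Phi(2\pi,\lambda)$ is the monodromy; it is holomorphic in $(\lambda,u)$. A {\it Bloch solution with exponent $\zeta$} is an element of $\ker(M-e^{2\pi i\zeta})$.

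3. We write $\lambda=z^n$, and $\omega$ denotes an $n$-th root of unity. Put $\delta=1/(10n)$. For $\omega\ne1$ and $0\neq m\in\Z$,
$$
U_{\omega,m}=\{z:\ |(\omega-1)z-m|<\delta\}.
$$
Note that $\omega U_{\omega,m}=U_{\omega^{-1},-m}$. For different $\omega$ the centres of these discs lie on different lines through $0$, so far from $0$ the discs are disjoint. A radius $R$ is {\it good} if the circle $|z|=R$ misses the closures of all discs. Since $2\delta(n-1)<1$, there are arbitrarily large good radii. A point $z$ is {\it non-resonant} if $|(\omega-1)z-m|>\delta/2$ for all $\omega\ne1$, $m\in\Z$.

\section{Floquet theory at high energies}\label{S:Floquet}

In this section $u$ runs over a bounded subset of $\cU_0$, the numbers $|z|$, $|m|$ are large in terms of the bound, and all estimates are uniform in $u$.

\subsection{Bloch solutions}

For $y=e^{i\zeta x}\sum c_ke^{ikx}$ the equation $Ly=z^ny$ reads $(\Delta+V)c=0$, where $\Delta$ is diagonal and
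$$
\Delta_l=\prod_\omega(\zeta+l-\omega z),\qquad V_{kl}=\sum_j\hat u_j(k-l)(\zeta+l)^{n-j}.
$$
A Bloch solution is of class $C^n$, so $Vc\in\ell^1$ and hence $\Delta c\in\ell^1$.

Let $I\subset\Z$ consist of one or two elements, and let $I'$ be its complement. Assume that $|\zeta+l|\le2|z|$ for $l\in I$, and that $|\zeta+l-\omega z|\ge\delta/4$ for $l\in I'$ and all $\omega$. Put $R_l=|z|+|\zeta+l|$. All factors of $\Delta_l$ except the smallest one are at least $cR_l$ in modulus, so $|\Delta_l|\ge cR_l^{n-1}$ on $I'$. With $b(k)=\sum_j|z|^{1-j}|\hat u_j(k)|\le a(k)/|z|$ we get
\begin{equation}\label{E:entries}
|V_{kl}/\Delta_l|\le Cb(k-l)\quad(l\in I'),\qquad |V_{kl}|\le C|z|^{n-1}b(k-l)\quad (l\in I),
\end{equation}
where $C$ depends only on $n$. So the equations with $k\in I'$ are solved for $(\Delta_lc_l)_{l\in I'}\in\ell^1$ by a Neumann series. Therefore $c\mapsto c_I$ identifies the Bloch solutions with exponent $\zeta$ with $\ker(\Delta_I+S)$, where
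\begin{equation}\label{E:S}
S=V_{II}-V_{II'}\Delta^{-1}V_{I'I}+V_{II'}\Delta^{-1}V_{I'I'}\Delta^{-1}V_{I'I}-\ldots=O(z^{n-2}).
\end{equation}
The matrix $S$ is holomorphic in $(\zeta,z,u)$. Moreover, $\sum_{I'}R_l^{n-1}|c_l|=O(z^{n-2}|c_I|)$, whence
\begin{equation}\label{E:deriv}
D^jy=e^{i\zeta x}\Bigl(\sum_{l\in I}c_l(\zeta+l)^je^{ilx}+O(z^{j-1}|c_I|)\Bigr),\qquad 0\le j<n.
\end{equation}
We apply this in two cases.

\medskip
{\it Non-resonant case.} Let $z$ be non-resonant, $|\zeta-z|\le\delta/4$ and $I=\{0\}$. The reduced equation has the form $\zeta-z+O(1/z)=0$. By Rouch\'e's theorem it has one root $\zeta(z)=z+O(1/z)$. The solution $\psi(x,z)$ with $c_0=1$ is holomorphic in $z$, and
\begin{equation}\label{E:asympt}
D^j\psi(x,z)=e^{i\zeta(z)x}z^j(1+O(1/z)),\qquad 0\le j<n.
\end{equation}
The contour $\{e^{2\pi i\zeta}:|\zeta-z|=\delta/4\}$ contains no eigenvalue of the monodromy of $tu$ for $0\le t\le1$. Comparing with $t=0$, we see that its Riesz projector $\Pi(z)$ for $M(z^n)$ has rank one.

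\medskip
{\it Resonant case.} Fix $(\omega,m)$, put $\alpha=\zeta-z$, $\beta=\zeta+m-\omega z$, and consider the bidisc $|\alpha|,|\beta|<1/4$. Here we can take $I=\{0,m\}$, because for $\omega'\ne1,\omega$ the number $(\omega'-1)/(\omega-1)$ is not real, so that $\omega'z$ is far from $\zeta+\Z$. Dividing the rows of $\Delta_I+S$ by $\Delta_0/\alpha$ and $\Delta_m/\beta$, we obtain a holomorphic matrix
$$
G=\diag(\alpha,\beta)+O(1/m).
$$
By the Cauchy estimates and the contraction principle its diagonal entries have exactly one common zero $(\zeta_*,z_*)$. At this point $\alpha,\beta=O(1/m)$, and it depends holomorphically on $u$.

As before, for $z\in U_{\omega,m}$ the contour $|\zeta-z|=1/8$ defines a holomorphic Riesz projector $\Pi_{\omega,m}(z)$ of rank two. On the non-resonant annulus in $U_{\omega,m}$ it equals $\Pi(z)+\Pi(\omega z)$.

\begin{Def}
Put $\gamma_{\omega,m}(u)=S_{m0}(\zeta_*,z_*)$. The gap $(\omega,m)$ is {\it closed} if at some point of the bidisc the space of Bloch solutions is two-dimensional.
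\end{Def}

The substitution $(\zeta,z)\mapsto(\zeta+m,\omega z)$ shows that $S_{0m}(\zeta_*,z_*)=\gamma_{\omega^{-1},-m}$. A gap is closed iff $G$ vanishes somewhere, and this can happen only at $(\zeta_*,z_*)$. Hence
\begin{equation}\label{E:closed}
\text{the gap $(\omega,m)$ is closed}\quad\Longleftrightarrow\quad\gamma_{\omega,m}=\gamma_{\omega^{-1},-m}=0.
\end{equation}

\begin{lemma}\label{L:extend}
If the gap $(\omega,m)$ is closed, then $\zeta(z)$ and $\psi(x,z)$ extend holomorphically to $U_{\omega,m}$, and \eqref{E:asympt} holds there.
\end{lemma}

\begin{proof}
On a slightly smaller bidisc we have $G=(\zeta-\zeta_*)G_1+(z-z_*)G_2$, where $G_1=1+O(1/m)$ and $G_2=-\diag(1,\omega)+O(1/m)$. For $z\in U_{\omega,m}$ substitute $\zeta=\zeta_*+\sigma(z-z_*)$ with $|\sigma-1|\le|\omega-1|/2$. Then
$$
G/(z-z_*)=\diag(\sigma-1,\sigma-\omega)+O(1/m).
$$
The determinant has a unique root $\sigma(z)=1+O(1/m)$, and the kernel is spanned by a holomorphic vector $(1,O(1/m))$. This gives a Bloch solution with exponent $z+O(1/m)$. It satisfies \eqref{E:asympt} by \eqref{E:deriv}, and at non-resonant points it equals $\psi$ by uniqueness.
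\end{proof}

\subsection{Gap coordinates}

Define linear functions
$$
\gamma^0_{\omega,m}(u)=\sum_{j=2}^n\hat u_j(m)\Bigl(\frac m{\omega-1}\Bigr)^{n-j}.
$$
The $n-1$ numbers $1/(\omega-1)$ are distinct. So, by the Vandermonde determinant, the $\gamma^0_{\omega,m}$ with fixed $m$ are coordinates on the $m$-th Fourier mode, and $\sum_\omega|\gamma^0_{\omega,m}|$ is comparable to $a(m)$, uniformly in $m$.

\begin{Def}
$\Theta_N(u)$ is the collection $w=(w_2,\ldots,w_n)$ which has the same Fourier modes as $u$ for $|m|\le N$, and satisfies $\gamma^0_{\omega,m}(w)=\gamma_{\omega,m}(u)$ for $|m|>N$.
\end{Def}

\begin{Prop}\label{P:chart}
Let $u\in\cU_s$. For all large $N$ the following holds.
\begin{enumerate}
\item $\Theta_N$ maps the ball of radius $2$ about $u$ in $\cU_s$ biholomorphically onto an open set containing the ball of radius $1$ about $\Theta_N(u)$. The inverse map has Lipschitz constant $2$.
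\item If $v$ lies in the first ball and $\Theta_N(v)$ consists of trigonometric polynomials, then $v$ is smooth.
\end{enumerate}
\end{Prop}

\begin{proof}
Since $\zeta_*=m/(\omega-1)+O(1)$, we have $|V_{m0}-\gamma^0_{\omega,m}|\le Ca(m)/|m|$. By \eqref{E:entries}, the term of $S_{m0}$ with $p+1$ factors $V$ is bounded by
$$
C^{p+1}|z|^{n-1}\sum_{k_0+\ldots+k_p=m}b(k_0)\cdots b(k_p).
$$
In each summand some $|k_i|$ is at least $|m|/(p+1)$. As $|z|$ is comparable to $|m|$, for this factor $|z|^{n-1}b(k_i)\le C(p+1)^na(k_i)$. For the other factors we use $b\le a/|z|$. Enlarging $C$, we get
$$
|\gamma_{\omega,m}-\gamma^0_{\omega,m}|\le\frac C{|m|}a(m)+\sum_{p\ge1}\Bigl(\frac C{|m|}\Bigr)^pa^{*(p+1)}(m),
$$
where $*$ denotes convolution. The weight $(1+|k|)^s$ is submultiplicative. So for $\|v\|_s\le K$ and $N\ge N(K)$,
\begin{equation}\label{E:gain}
\|\Theta_N(v)-v\|_{s+1}\le C(K),\qquad \|\Theta_N(v)-v\|_s\le C(K)/N.
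\end{equation}
The map $\Theta_N$ is bounded and has holomorphic coordinates, so it is holomorphic. Take $K=\|u\|_s+3$. By the Cauchy estimates, for large $N$ the derivative of $\Theta_N-\mathrm{id}$ has norm at most $1/2$ on the ball of radius $2$. This gives item 1.

In item 2 suppose that $v\in\cU_t$. Applying \eqref{E:gain} with $t$ in place of $s$, and with a larger $N$, we get $v\in\cU_{t+1}$. Hence $v$ lies in every $\cU_t$.
\end{proof}

\subsection{Matrix form of the centraliser}

\begin{Def}
$\bC(L)$ is the algebra of $n\times n$ matrices over $\C[\lambda]$ which commute with $M(\lambda)$. It is a finitely generated $\C[\lambda]$-module.
\end{Def}

If $L$ is smooth, every operator has a unique expansion
\begin{equation}\label{E:expansion}
Q=\sum_{0\le j<n,\ k\ge0}f_{jk}(x)D^jL^k.
\end{equation}
Suppose $[Q,L]=0$. The expansions of $Q,DQ,\ldots,D^{n-1}Q$ show that $Q$ acts on the Cauchy data at $x$ of solutions of $Ly=\lambda y$ by a matrix $F(x,\lambda)$ polynomial in $\lambda$. Its entries depend on finitely many derivatives at $x$ of the coefficients of $Q$ and $L$, and
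\begin{equation}\label{E:Fx}
F(x,\lambda)=\Phi(x,\lambda)F(\lambda)\Phi(x,\lambda)^{-1},\qquad F(\lambda):=F(0,\lambda).
\end{equation}
The first row of $F(x,\lambda)$ is $(\sum_kf_{jk}\lambda^k)_j$, so $F(\lambda)$ determines $Q$. If $Q\in\cD$, then $F\in\bC(L)$. Thus the centraliser of $L$ in $\cD$ is embedded in $\bC(L)$.

Now let $u\in\cU_0$ and $F\in\bC(L)$. For non-resonant $z$ the matrix $F(z^n)$ commutes with $\Pi(z)$, so it multiplies $\psi(\cdot,z)$ by a number $q_F(z)$. The function $q_F$ is a root of the characteristic polynomial of $F(z^n)$. The roots of this polynomial have no branch points far from $0$, so $q_F$ extends across the discs $U_{\omega,m}$ and is meromorphic at $z=\infty$. By \eqref{E:asympt} the solutions $\psi(\cdot,\omega z)$ form a basis when $|z|$ is a large good radius. Hence $F\mapsto q_F$ is an injective homomorphism.

\begin{lemma}\label{L:forced}
Suppose that $F\in\bC(L)$ and $q_F(\omega z)\not\equiv q_F(z)$. Then the gaps $(\omega,m)$ are closed for all large $|m|$.
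\end{lemma}

\begin{proof}
For large $|m|$ we have $q_F(z)\ne q_F(\omega z)$ everywhere on $U_{\omega,m}$. These two numbers are the eigenvalues of $F(z^n)$ on the image of $\Pi_{\omega,m}(z)$: this is true on the non-resonant annulus, and therefore on the whole disc. So the image is a sum of two holomorphic eigenlines of $F$. The monodromy acts on them by $e^{2\pi i\zeta_1(z)}$ and $e^{2\pi i\zeta_2(z)}$, with holomorphic $\zeta_j$ satisfying $|\zeta_j-z|<1/8$. On the annulus $\zeta_2-\zeta_1=(\omega-1)z-m+O(1/m)$. By Rouch\'e's theorem $\zeta_1=\zeta_2$ at some point of the disc, and there we have two independent Bloch solutions.
\end{proof}

\begin{Prop}\label{P:fg}
Suppose that $L$ is smooth and that all gaps with $|m|>N$ are closed.
\begin{enumerate}
\item Let $F(\lambda)$ be an entire matrix function commuting with $M$. Assume that its eigenvalue $q$ on $\psi(\cdot,z)$ is non-zero and meromorphic at $\infty$, $q=cz^{d}+\ldots$ with $c\neq 0$. Then $F$ is the matrix of an operator $cD^d+\ldots\in\cD$ commuting with $L$.
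\item $L$ is finite-gap, and the spectral curve of its centraliser has arithmetic genus $g\le(n-1)N$.
\end{enumerate}
\end{Prop}

\begin{proof}
By lemma \ref{L:extend}, $\psi$ is holomorphic and satisfies \eqref{E:asympt} for all large $z$. Let $W(x,z)$ be the matrix $(D^j\psi(x,\omega z))_{j,\omega}$. Then
\begin{equation}\label{E:W}
W=\diag(z^j)\,\bigl((\omega^j)+O(1/z)\bigr)\,\diag(e^{i\zeta(\omega z)x}).
\end{equation}

1. Define $F(x,\lambda)$ by \eqref{E:Fx}. It is entire in $\lambda$, and smooth and periodic in $x$. For large $z$ it equals $W\diag(q(\omega z))W^{-1}$, which is $O(z^{d+n-1})$ by \eqref{E:W}. So it is a polynomial in $\lambda$ of bounded degree. Its first row defines, through \eqref{E:expansion}, an operator $Q\in\cD$ which acts on the solutions of $Ly=\lambda y$ as $F(\lambda)$. The operator $[Q,L]$ annihilates all eigenfunctions of $L$, so it is zero. Finally, $Q\psi=q\psi$ gives $\sum f_{jk}(x)z^{j+nk}(1+O(1/z))=q(z)$, which determines the highest term of $Q$.

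2. For generic $\lambda$ the spectrum of $M(\lambda)$ is simple, and its centraliser $\mathcal V_\lambda$ is spanned by $1,M,\ldots,M^{n-1}$. So $\lambda\mapsto\mathcal V_\lambda$ extends to a holomorphic map from $\C$ to a Grassmannian. For large generic $\lambda$ the space $\mathcal V_\lambda$ is also spanned by the powers of $W(0,z)\diag(\omega z)W(0,z)^{-1}$. This matrix is a single-valued function of $\lambda$, meromorphic at $\infty$. Hence the map extends to $\mathbb P^1$, and $\mathcal V$ is an algebraic subbundle of rank $n$. Its module of polynomial sections is $\bC(L)$.

By item 1 all elements of $\bC(L)$ come from operators. Choose a $\C[\lambda]$-basis $F_0,\ldots,F_{n-1}$ with minimal sum of orders $d_i$. The $d_i$ are distinct modulo $n$, since otherwise we could cancel a highest term. So the rank is one. The arithmetic genus $g$ is the number of gaps in the semigroup of orders, so $\sum d_i=ng+n(n-1)/2$. Therefore the polynomial
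$$
E(\lambda)=\det(\tr F_iF_j)=\det\bigl(q_{F_i}(\omega z)\bigr)^2
$$
has degree $2g+n-1$. We have $\disc M=h^2E$, where the entire function $h$ is the determinant of $1,M,\ldots,M^{n-1}$ in the frame $(F_i)$.

Let $R$ be a large good radius, and let $\nu$ be the number of discs $U_{\omega,m}$ inside $|z|=R$. For $u=0$ the function $\disc M$ has $n-1+\nu$ zeros in $|\lambda|<R^n$. By Rouch\'e's theorem the same holds for $L$. A pair of closed gaps $(\omega,m)$, $(\omega^{-1},-m)$ gives a two-dimensional eigenspace of $M$, and different pairs give different eigenspaces. The order of $h$ at a point is at least the number of such eigenspaces there. So $h^2$ has at least $\nu-2(n-1)N$ zeros in the disc, and $\deg E\le n-1+2(n-1)N$.
\end{proof}

\section{Finite-gap approximation}\label{S:approx}

\subsection{Approximation of one operator}

\begin{proof}[Proof of theorem \ref{T:one}]
Let $u_{\le N}$ be the Fourier truncation of $u$. By \eqref{E:gain} the numbers $\gamma_{\omega,m}(u)$ decrease faster than any power of $m$. So $\|\Theta_N(u)-u_{\le N}\|_s=O(N^{-k})$ for all $s,k$. Define $L_N$ by $\Theta_N^{-1}(u_{\le N})$, using proposition \ref{P:chart} with $s=0$. By \eqref{E:closed}, it is the only operator in the ball of radius $2$ about $u$ in $\cU_0$ which has the same modes $|m|\le N$ as $L$ and has all gaps with $|m|>N$ closed. For any $s$ and large $N$, proposition \ref{P:chart} in $\cU_s$ therefore gives the same operator. Items 1 and 2 now follow from propositions \ref{P:chart} and \ref{P:fg}.

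The involutions $L\mapsto(-1)^n\bar L$ and $L\mapsto(-1)^nL^t$ are bounded on $\cU_0$ and commute with truncation. They transform a two-dimensional space of Bloch solutions at $(\zeta,z)$ into one at $(-\bar\zeta,-\bar z)$ and at $(-\zeta,-z)$ respectively. For the second one we use that the solution spaces of an equation and of its transpose are dual. So both involutions preserve the condition that all gaps with $|m|>N$ are closed, and so does their composition $L\mapsto L^*$. Item 3 follows from uniqueness.
\end{proof}

\subsection{Approximation of a commutative ring}

We shall impose finitely many equations on the perturbation, and we do not know that they are independent. The next lemma makes this unnecessary. It belongs to the theory of analytic sets of finite codimension \cite{R}; we include a proof.

\begin{lemma}\label{L:dense}
Let $X$ be a complex Banach space and $X_0$ a dense linear subspace. Let $Z$ be the common zero set of $e<\infty$ holomorphic functions on an open subset of $X$. Then $Z\cap X_0$ is dense in $Z$.
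\end{lemma}

\begin{proof}
Fix an open set meeting $Z$. Consider its open subsets $O$ meeting $Z$, together with holomorphic submersions $H:O\to\C^k$ vanishing on $Z\cap O$ (we allow $k=0$). A $k$-dimensional transversal to $H^{-1}(0)$ through a point of $Z$ meets $Z$ in an isolated point, so $k\le e$. Take $k$ maximal, and shrink $O$ so that $Y=H^{-1}(0)$ is biholomorphic to a ball.

Suppose one of the $e$ functions is not identically zero on $Y$. Let $\nu\ge1$ be the least order of vanishing of its restriction at a point of $Z\cap O$. Then some derivative of order $\nu-1$ vanishes on $Z\cap O$ and has non-zero differential on $Y$ at a point of $Z$. Adding it to $H$ contradicts maximality. Hence $Z\cap O=Y$.

Take $y\in Y$ and a $k$-dimensional subspace $E\subset X_0$ on which $dH(y)$ is invertible. For $y'\in X_0$ close to $y$, the affine space $y'+E\subset X_0$ meets $Y$ by the implicit function theorem.
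\end{proof}

\begin{Prop}\label{P:main}
Let $u\in\cU_s$. There are smooth finite-gap operators $L'$, arbitrarily close to $L$ in $\cU_s$, and embeddings of $\C[\lambda]$-algebras $\bC(L)\to\bC(L')$, $F\mapsto F'$, such that:
\begin{enumerate}
\item $q_{F'}=q_F$, and $F'$ is the matrix of an operator from $\cD$ whose highest term is that of $q_F(D)$;
\item $F'\to F$ uniformly on a fixed disc as $L'\to L$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\Omega$ be the group of those $\omega$ for which $q_F(\omega z)=q_F(z)$ for all $F\in\bC(L)$. Choose $N$ so large that proposition \ref{P:chart} applies and the gaps $(\omega,m)$ of $L$ with $\omega\notin\Omega$, $|m|>N$ are closed (lemma \ref{L:forced}). Choose a large good radius $R$ such that the discs with $|m|\le N$ lie inside $|z|=R$ and all $q_F$ are holomorphic for $R\le |z|<\infty$. The latter is possible because $\bC(L)$ is finitely generated. The spectrum of $M$ is simple on $|\lambda|=R^n$. Let $d(\lambda)$ be the monic polynomial whose zeros are those of $\disc M$ in $|\lambda|<R^n$, with multiplicities.

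{\it Step 1: the choice of $L'$.} Let $X\subset\cU_s$ be the closed subspace given by $\gamma^0_{\omega,m}=0$ for $\omega\notin\Omega$, $|m|>N$. It contains $\Theta_N(u)$, and its subspace $X_0$ of trigonometric polynomials is dense. For $w\in X$ near $\Theta_N(u)$ let $L'$ correspond to $\Theta_N^{-1}(w)$. We mark all objects attached to $L'$ by a prime. The condition
\begin{equation}\label{E:jets}
M'(\lambda)\equiv M(\lambda)\pmod{d(\lambda)^3}
\end{equation}
is a finite system of holomorphic equations on $w$, satisfied by $\Theta_N(u)$. By lemma \ref{L:dense} it has solutions $w\in X_0$ arbitrarily close to $\Theta_N(u)$. For such $w$ the operator $L'$ is smooth. All but finitely many of its gaps are closed, among them all gaps with $\omega\notin\Omega$, $|m|>N$.

{\it Step 2: the matrix $F'$ for $|\lambda|\le R^n$.} By \eqref{E:jets} and the maximum principle, $\|M'-M\|\le\varepsilon|d|^3$ on this disc, where $\varepsilon\to0$ as $L'\to L$. Let $d(\lambda)\ne0$. The eigenvalues $\mu$ of $M$ are bounded and $|\disc M|\ge c|d|$. So, after decreasing $c$, their mutual distances are at least $c|d|$, and the spectral projectors
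$$
P_\mu=\prod_{\tilde\mu\ne\mu}\frac{M-\tilde\mu}{\mu-\tilde\mu}
$$
have norm $O(|d|^{-1})$. On the circle of radius $c|d|/3$ about $\mu$ the resolvent of $M$ is therefore $O(|d|^{-2})$. For small $\varepsilon$ this circle defines a rank one Riesz projector $P'_\mu$ of $M'$, and the resolvent identity gives
$$
\|P'_\mu-P_\mu\|=O(|d|\cdot|d|^{-4}\cdot\varepsilon|d|^3)=O(\varepsilon).
$$
For $F\in\bC(L)$ write $F=\sum f_\mu P_\mu$ and put $F'=\sum f_\mu P'_\mu$. The eigenvalues $f_\mu$ of $F$ are bounded, so $F'-F=O(\varepsilon)$. Thus $F'$ is single-valued, holomorphic and bounded off the zeros of $d$, and it extends to the whole disc. It commutes with $M'$, and near the boundary circle
\begin{equation}\label{E:outside}
F'(\lambda)=\sum_{z^n=\lambda}q_F(z)\Pi'(z).
\end{equation}

{\it Step 3: the matrix $F'$ for $|\lambda|\ge R^n$.} We use \eqref{E:outside} as the definition. A summand is holomorphic as long as $z$ is non-resonant. When $z$ enters a disc $U_{\omega,m}$, necessarily with $|m|>N$, the point $\omega z$ enters $U_{\omega^{-1},-m}$. We have to extend
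$$
q_F(z)\Pi'(z)+q_F(\omega z)\Pi'(\omega z)
$$
from the annulus to the disc. If $\omega\in\Omega$, the extension is $q_F(z)\Pi'_{\omega,m}(z)$. If $\omega\notin\Omega$, the gap is closed, so by lemma \ref{L:extend} the solutions $\psi'(\cdot,z)$, $\psi'(\cdot,\omega z)$ form a holomorphic frame of the image of $\Pi'_{\omega,m}(z)$. The extension is then $\Pi'_{\omega,m}(z)$ followed by the operator $\diag(q_F(z),q_F(\omega z))$ in this frame.

So $F'$ is entire, commutes with $M'$, and has the eigenvalue $q_F$ on $\psi'$. Proposition \ref{P:fg} shows that $L'$ is finite-gap and gives item 1. Since $q_{F'}=q_F$, the map $F\mapsto F'$ is an injective homomorphism. Item 2 was proved in step 2.
\end{proof}

\begin{proof}[Proof of theorem \ref{T:ring}]
Embed $B$ in $\bC(L)$ and apply proposition \ref{P:main}. We obtain embeddings $Q\mapsto Q'$ of $B$ into $\cD$ with $L'$ finite-gap. As $L'\to L$ in $\cU_s$, formula \eqref{E:Fx} shows that $F'(x,\lambda)\to F(x,\lambda)$ in $C^s$, uniformly on a disc in $\lambda$. The order of $Q'$ does not depend on $L'$, so the expansion \eqref{E:expansion} of $Q'$ has a bounded number of terms. By the Cauchy formula its coefficients converge in $C^s$ to those of $Q$. Hence $Q'\to Q$ in $C^{s-e}$, where $e$ depends only on $Q$. The highest term of $Q'$ is fixed, so $\ord Q'=\ord Q$. The algebra $B$ is a finitely generated $\C[L]$-module, and it remains to let $s\to\infty$ and take a diagonal sequence.
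\end{proof}

\begin{rem}
Any finite set of holomorphic conditions satisfied by $L$ can be added to \eqref{E:jets}. For example, in theorem \ref{T:ring} one can keep the monodromy at finitely many values of $\lambda$, and finitely many Fourier coefficients of $L$.
\end{rem}

\section{Periodic operators with a given spectral curve}\label{S:exist}

In this section we prove theorem \ref{T:exist}. The ring $A=\mathcal O(C\setminus p)$ is contained in its normalisation, with the same orders of poles, so we may assume that $C$ is smooth.

\subsection{The Krichever--Novikov construction}

Choose a local coordinate $\kappa^{-1}$ at $p$ which has the boundary of a small disc in $C$ as its natural boundary (a lacunary series in another coordinate will do). Rescale it so that it identifies a neighbourhood of a smaller closed disc with a neighbourhood of $\{|\kappa|\ge1\}$. Let $\cB$ be the Banach algebra of absolutely convergent Laurent series on $|\kappa|=1$. Let $\cB_{\le j}$ consist of the series with exponents at most $j$, and let $\cB_C\supset A$ be the closed subalgebra of functions extending holomorphically to the complement of the disc in $C$.

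For $K\ge1$ the sum $\cB_{\le-K}+\cB_C$ is direct, and the quotient of $\cB$ by it is $H^1(C,\mathcal O(-Kp))$. Contour integration identifies the dual of this quotient with $H^0(C,\Omega^1(Kp))$. A differential annihilating $\C[\kappa]$ has the form $dP(\kappa)$ with a polynomial $P$. It must vanish, since otherwise $\kappa$ would be an algebraic function of an abelian integral and could be continued across its natural boundary. Hence there is a finite-dimensional space $V\subset\kappa\C[\kappa]$ with
\begin{equation}\label{E:split}
\cB=\cB_{\le-K}\oplus V\oplus\cB_C.
\end{equation}

Take a line bundle on $C$ with $H^0=H^1=0$. Trivialise it on the circle so that its sections over the disc give $\cB_{\le-1}$. Its sections over the complement of the disc then give a closed $\cB_C$-module $W_0$ with $\cB=W_0\oplus\cB_{\le-1}$. Fix a neighbourhood $\mathcal N$ of $1$ in $SL_r(\cB)$ such that for $g\in\mathcal N$ the space of rows decomposes as $\cB^r=W_0^r\oplus\cB_{\le-1}^rg$.

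Put $e_i=E_{i,i+1}$ for $1\le i<r$, $e_r=\kappa E_{r1}$, and $\Lambda=\sum e_i$. Let $v$ be the row $(1,0,\ldots,0)$. The rows $v\Lambda^k$, $k\in\Z$, are the monomial basis of $\cB^r$, and those with $k<0$ span $\cB^r_{\le-1}$ topologically. For a smooth traceless diagonal matrix $h(x)$ define $\Psi$ by
\begin{equation}\label{E:control}
\partial\Psi=(\Lambda+h(x))\Psi,\qquad\Psi(0)=1.
\end{equation}

\begin{Def}
A {\it control} is such a matrix $h$ on an interval $[0,T]$ which vanishes near the ends. It is {\it admissible} if for each $x$ the matrix $\Psi(x)$ is an element of $\mathcal N$ multiplied on the left by a diagonal matrix independent of $\kappa$.
\end{Def}

We recall the construction of \cite{KN}. For an admissible control, extended by zero, and $x$ near $[0,T]$ there is a unique row
\begin{equation}\label{E:BA}
\varphi(x)=(v+\xi(x))\Psi(x)\in W_0^r,\qquad \xi=\sum_{k\ge1}\xi_k(x)v\Lambda^{-k}\in\cB^r_{\le-1},
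\end{equation}
and it is smooth in $x$. We have $\partial^k\varphi=(v\Lambda^k+\text{lower terms})\Psi$. So for $f\in A$ with a pole of order $d$ there is a unique operator $L_f$ such that $L_f\varphi-f\varphi\in\cB^r_{\le-1}\Psi$. It has order $rd$ and constant highest coefficient. The difference also lies in $W_0^r$, so $L_f\varphi=f\varphi$, and $f\mapsto L_f$ is an embedding of algebras.

The coefficients of $L_f$ are polynomials, depending only on $f$, in the derivatives of $h$ and $\xi_1,\ldots,\xi_{rd}$. The coefficient of $\partial^{rd-1}$ is zero. Indeed, for $f=\kappa^d+\ldots$ the coefficient of $v\Lambda^{rd-1}$ is $\xi_1+d\tr h=\xi_1$ in $\partial^{rd}\varphi$, and it is $\xi_1$ in $f\varphi$ because $r\ge2$.

\subsection{The choice of functional parameters}

\begin{lemma}\label{L:control}
For every $K\ge1$ there is an admissible control such that $\Psi(T)=g_-g_C$, where $g_-\in1+\mathrm{Mat}_r(\cB_{\le-K})$ has determinant one and $g_C\in SL_r(\cB_C)$.
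\end{lemma}

\begin{proof}
We use the Lie saturation argument of geometric control theory, cf.\ \cite{JK}. By a {\it word} we mean a product $e^{t_k\Lambda_k}\cdots e^{t_1\Lambda_1}$, where $t_i\ge0$ and $\Lambda_i=d_i^{-1}\Lambda d_i$ with diagonal $d_i\in SL_r(\C)$. Running through the factors from right to left gives a path from $1$ to the value of the word.

Call $X\in\mathfrak{sl}_r(\C[\kappa])$ {\it attainable} if for every $\varepsilon>0$ there is a word with the following properties. Its $\Lambda_i$ are fixed and its $t_i$ depend continuously on $\theta\in[0,1]$; its value is within $\varepsilon$ of $e^{\theta X}$; and its path stays within $\varepsilon$ of the arc $\{e^{\theta'X}:0\le\theta'\le\theta\}$. Positive multiples of attainable elements are attainable. We have
$$
\bigl(e^{\theta X/k}e^{\theta Y/k}\bigr)^j-e^{j\theta(X+Y)/k}\to0,\qquad
\bigl(e^{\tau X}e^{\tau Y}e^{-\tau X}e^{-\tau Y}\bigr)^j-e^{j\theta[X,Y]/k}\to0
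$$
as $k\to\infty$, where $\tau=\sqrt{\theta/k}$, uniformly in $\theta$ and $j\le k$. So sums of attainable elements are attainable, and $\pm[X,Y]$ are attainable if $\pm X,\pm Y$ are.

The matrices $d^{-1}\Lambda d$ are the sums $X=\sum a_ie_i$ with $\prod a_i=1$. This set is stable under multiplication by $r$-th roots of unity. These roots add up to zero, so $-X$ is attainable along with $X$. Since $r\ge2$, the $a_i$ are distinct non-trivial characters of the connected group $\prod a_i=1$. Hence no non-zero real linear function vanishes on our set, and its real span is $\sum\C e_i$. The Lie algebra generated by this space contains $\kappa\,\mathfrak{sl}_r(\C[\kappa])$. Therefore every element of $\mathfrak{sl}_r\otimes V$ is attainable.

By \eqref{E:split} and the inverse function theorem, every $g\in SL_r(\cB)$ near $1$ is uniquely of the form $e^{X_-}e^{\pi(g)}e^{X_C}$, with small traceless matrices over $\cB_{\le-K}$, $V$, $\cB_C$. Let $X_1,\ldots,X_l$ be a real basis of $\mathfrak{sl}_r\otimes V$, and put $g(\theta)=e^{\theta_1X_1}\cdots e^{\theta_lX_l}$. The map $\pi\circ g$ is a local diffeomorphism at $0$. On a small closed ball about $0$ we can approximate $g(\theta)$ uniformly by a continuous family of words, treating the positive and negative parts of each $\theta_i$ separately. The paths of these words stay in a small ball about $1$ whose double lies in $\mathcal N$.

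A word can be rewritten as $d_k^{-1}e^{t_k\Lambda}(d_kd_{k-1}^{-1})\cdots e^{t_1\Lambda}d_1$. Each factor $e^{t_i\Lambda}$ is produced in \eqref{E:control} by $h=0$. A diagonal factor $e^H$, $\tr H=0$, is approximated by taking $h=\rho(x)H$ on a short interval, where $\rho\ge0$ is a bump function of integral $1$. Along this interval the transition matrix differs from $\exp(H\int\rho)$ by a quantity of the order of the length of the interval. So we obtain a continuous family of admissible controls whose end values approximate $g(\theta)$ uniformly. By invariance of the Brouwer degree, one of them satisfies $\pi(\Psi(T))=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{T:exist}]
Fix generators $f_1,\ldots,f_e$ of $A$, with $f_1$ non-constant, and take the control of lemma \ref{L:control} for a large $K$. For small $x$ we have $\Psi(x)=e^{x\Lambda}$ and $\Psi(T+x)=e^{x\Lambda}g_-g_C$. So
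$$
\varphi(x)g_C=(v+\xi(x))\,e^{x\Lambda}g_-^{-1}e^{-x\Lambda}\,\Psi(T+x).
$$
The left hand side lies in $W_0^r$. The $j$-th Taylor coefficient in $x$ of $e^{x\Lambda}g_-^{-1}e^{-x\Lambda}-1$ has entries in $\cB_{\le j-K}$. Thus modulo $x^K$ the row $\varphi(x)g_C$ satisfies the conditions \eqref{E:BA} which determine $\varphi(T+x)$. Consequently the $j$-th Taylor coefficient of $\xi(T+x)-\xi(x)$ lies in $\cB^r_{\le j-K}$ for $j<K$.

So if $K$ is large, the coefficients of $L_{f_1},\ldots,L_{f_e}$ have the same derivatives at $0$ and $T$ up to any prescribed order. Rescale $x$ so that $T=2\pi$, and multiply $f_1$ by a constant so that $L=L_{f_1}$ is normalized. Then the periodic extension of $L$ lies in $\cU_0$. Moreover, the matrices \eqref{E:Fx} of the operators $L_{f_i}$ take the same value at $x=0$ and $x=2\pi$, that is, they commute with $M$. We have obtained an embedding $A\to\bC(L)$ sending $f_1$ to $\lambda$.

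By proposition \ref{P:main}, $A$ embeds into the centraliser in $\cD$ of a smooth finite-gap operator $L'$, with $f_1\mapsto L'$. All operators in the image have constant highest coefficients. Minus the order of the image is a valuation of $\C(C)$ which is negative on $f_1$, so it is a multiple of the valuation at $p$. The factor is $r$, because $\ord L'=\ord L$.
\end{proof}

\end{document}
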